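\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}{Problem}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\tM}{\widetilde{\mathcal M}}
\newcommand{\tN}{\widetilde{\mathcal N}}
\newcommand{\J}{\mathcal J}
\newcommand{\Pa}{\mathcal P}
\newcommand{\Ha}{\mathcal H}
\newcommand{\U}{\mathcal U}
\newcommand{\cS}{\mathcal S}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cI}{\mathcal I}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathbb F}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\D}{\mathbf D}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\PHom}{ParHom}
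\DeclareMathOperator{\SHom}{SParHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\Higgs}{Higgs}
\DeclareMathOperator{\Coh}{Coh}
\newcommand{\odeg}{\overline{\deg}}

\title{The order of vanishing of intersection numbers\\ on the moduli space of Higgs bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\M$ be the moduli space of stable Higgs bundles of rank $n$ and fixed determinant of coprime degree on a curve of genus $g\geq2$. We prove that the $\C^*$-equivariant intersection form of $\M$ vanishes to order exactly $(n-1)(g-1)$ in the equivariant parameter. The theorems of Hausel and Heinloth are the vanishing of the constant term. For $GL_n$ and $PGL_n$ we prove the vanishing, to the optimal order, modulo rational equivalence. A special case is the Newstead--Ramanan conjecture in the rational Chow ring of the moduli space of stable bundles.
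\end{abstract}

\section{Introduction}

Let $\Sigma$ be a smooth complex projective curve of genus $g\geq 2$ with canonical bundle $K$ and Jacobian $\J$. Fix coprime integers $n\geq2$ and $e$. Let $\tM$ be the moduli space of stable Higgs bundles $(E,\Phi)$ of rank $n$ and degree $e$, and let $\M\subset\tM$ be the locus with fixed determinant and trace-free Higgs field. They contain the moduli spaces $\tN$ and $\N$ of stable bundles. The group $\Gamma=\J[n]$ acts on $\M$, and $\M/\Gamma$ is the moduli space for $PGL_n$.

Motivated by Sen's conjecture on $L^2$ harmonic forms, Hausel \cite{hausel} proved for $n=2$ that the forgetful map $H^*_{cpt}(\M)\to H^*(\M)$ is zero. Hausel and Rodriguez-Villegas \cite{hrv} conjectured the same for $\M/\Gamma$ in every rank, and Heinloth \cite{heinloth} proved it. The simplest intersection number covered by these theorems is $\N\cdot\N=\pm\chi(\N)$.

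For $\N$ much more is known than $\chi(\N)=0$: its top $(n-1)(g-1)$ Chern classes vanish in rational cohomology. This is the Newstead--Ramanan conjecture, proved by Gieseker \cite{gieseker} for $n=2$, by Kiem and Li \cite{kiemli} for $n=3$, and by Teleman and Woodward \cite{tw} in general. These classes appear in the intersection theory of $\M$ once we use the action of $T=\C^*$ which scales the Higgs field. Indeed, writing $H^*_T(pt)=\Q[u]$, the equivariant self-intersection of $\N$ is
$$\sum_k c_k(T^*_\N)\,u^{\dim\N-k}.$$
This suggests the following question.

\begin{problem}
To what order in $u$ does the equivariant intersection form of $\M$ vanish?
\end{problem}

Our answer is:

\begin{theorem}\label{main}
The equivariant forgetful map
$$j_\M:H^*_{T,cpt}(\M)\longrightarrow H^*_T(\M)$$
is divisible by $u^{(n-1)(g-1)}$, and by no higher power of $u$.
\end{theorem}

Equivalently, the intersection number $\int_\M xy\in\Q[u]$ of two compactly supported equivariant classes is zero whenever
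$$\deg x+\deg y<\dim_{\mathbb R}\M+2(n-1)(g-1),$$
and this range cannot be enlarged. Setting $u=0$ gives the theorems of Hausel and Heinloth.

The forgetful map is the correspondence defined by the diagonal. Theorem~\ref{main} will be deduced from a statement about the diagonal as an algebraic cycle. We write $A^T$ for equivariant Chow groups with rational coefficients.

\begin{theorem}\label{chow}
The class of the diagonal in $A^T(\tM\times\tM)$ is divisible by $u^{n(g-1)+1}$. The class of the diagonal in $A^T(\M/\Gamma\times\M/\Gamma)$ is divisible by $u^{(n-1)(g-1)}$. Both exponents are optimal.
\end{theorem}

\begin{corollary}\label{cor}
\begin{enumerate}
\item Every complete subvariety of $\M/\Gamma$ has class zero in the rational Chow group of $\M/\Gamma$.
\item In the rational Chow ring of $\N$ we have $c_k(T_\N)=0$ for $k>n(n-1)(g-1)$.
\end{enumerate}
\end{corollary}

To our knowledge Theorem~\ref{chow} and its corollary are new even for $n=2$. In that rank Theorem~\ref{main} could presumably also be extracted from the relations of Hausel and Thaddeus \cite{ht2}. For $\M$ itself we obtain the statement in Chow groups only on the $\Gamma$-invariant part; the remaining part is treated in cohomology.

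Heinloth's theorem also says that no summand in the decomposition theorem for the Hitchin map is supported at the origin. The other supports are studied in \cite{dchm,chen}. We go in a different direction: Lemma~\ref{stalk} shows that Theorem~\ref{main} bounds the degrees of the stalk at the origin of every summand.

Several ideas below come from earlier work. The use of a degeneracy formula for a virtual Dirac bundle is Hausel's, and the formula we need is Markman's \cite{markman}. Theorem~\ref{van} is a parabolic and Chow-theoretic form of vanishing results of Earl and Kirwan \cite{ek} and of Lim, Moreira and Pi \cite{lmp}. Its proof combines wall-crossing with Hecke symmetry, as Szenes and Trapeznikova \cite{st} do for the Verlinde formula. Section~\ref{cone} adapts Heinloth's triangularity argument and the generation theorem of Sala and Schiffmann \cite{ss}.

Section~\ref{moduli} collects what we need about the moduli spaces. In Section~\ref{vanishing} we prove a vanishing theorem for integrals over moduli spaces of parabolic bundles. In Section~\ref{zero} we deduce that the locus $\Phi=0$ is divisible by a high power of $u$, first in a moduli space and then in the stack of all Higgs sheaves. Section~\ref{cone} extends this to all cycles on the nilpotent cone, and Section~\ref{proofs} completes the proofs.

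\section{Moduli spaces and their Chow groups}\label{moduli}

Chow groups have rational coefficients; see \cite{eg1,kresch} for equivariant Chow groups and for stacks. We denote by $t$ the character by which $T$ scales Higgs fields, and put $u=c_1(t)$. For $r\geq1$ let
$$\nu(r)=r(g-1)+1,\qquad\text{so that}\qquad \nu(r_1)+\nu(r_2)=\nu(r_1+r_2)+1 .$$
Everything we say about $\tM$ also holds for $n=1$.

\subsection{The space $\tM$ and its nilpotent cone}

The variety $\tM$ is smooth of dimension $2d$, where $d=n^2(g-1)+1$, and it has a $T$-equivariant universal family \cite{ht1}. The Hitchin map $h:\tM\to B$ is projective, and $T$ contracts the $d$-dimensional vector space $B$ to the origin. By the Bia\l ynicki-Birula decomposition, the groups $A^T$, $H^*_T$ and $H^*_{T,cpt}$ of $\tM$, of $\M$ and of their squares are free over $\Q[u]$, and reduce modulo $u$ to the ordinary groups (see \cite[\S3]{brion} for $A^T$).

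The following facts are recalled or proved in \cite[\S1]{heinloth}. A fixed point of $T$ has the form $E=E^1\oplus\dots\oplus E^s$, with $E^i\neq0$ and $\Phi(E^i)\subset E^{i-1}\otimes K$. Its \emph{type} is the list $\alpha=(r_i,e_i)$ of ranks and degrees of the $E^i$. The fixed points of type $\alpha$ form a smooth projective variety $F_\alpha$. The points whose limit at infinity lies in $F_\alpha$ form an affine bundle $F_\alpha^-$ over $F_\alpha$, of pure dimension $d$. The nilpotent cone $\Lambda=h^{-1}(0)$ is the disjoint union of the $F^-_\alpha$. Put
$$\odeg\, W=\deg W-\frac en\rank W,\qquad \mu(\alpha)=\sum_i i\,\odeg\, E^i .$$
Up to a positive factor, $\mu(\alpha)$ is the value of Hitchin's Morse function on $F_\alpha$. The boundary of $F_\alpha^-$ meets only those $F_\beta^-$ with $\mu(\beta)<\mu(\alpha)$.

\subsection{Parabolic bundles and parabolic Higgs bundles}

Fix two points $p\neq p'$ of $\Sigma$. A \emph{parabolic bundle} will mean a vector bundle $E$, of some rank $r$, with full flags in $E_p$ and $E_{p'}$. The graded lines at $p$ are $L_1,\dots,L_r$, where $L_1$ is a quotient of $E_p$. They carry real weights $a_1<\dots<a_r<a_1+1$. Likewise we have lines $L_i'$ and weights $a_i'$ at $p'$.

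A \emph{wall} in the space of weights is a hyperplane on which a numerical type of proper parabolic subbundle has the same slope as $E$. The equation of a wall involves both $a$ and $a'$, and it determines this numerical type up to passing to the complementary one. Weights on no wall are \emph{generic}. For generic weights and any degree, the stable parabolic bundles form a smooth projective variety $\Pa$ of dimension
$$d_r=r^2(g-1)+1+r(r-1).$$

A \emph{parabolic Higgs field} is a section of $\SHom(E,E)\otimes K(p+p')$, where $\SHom$ denotes strongly parabolic homomorphisms. Thus its residues are nilpotent with respect to the flags. The stable parabolic Higgs bundles form a smooth quasi-projective variety $\Ha$ of dimension $2d_r$ \cite{yokogawa}, and $\Pa\subset\Ha$ is the locus $\Phi=0$.

We normalize the universal bundles $\E$ on $\Pa\times\Sigma$ and $\Ha\times\Sigma$ by trivializing $L'_1$. They are then $T$-equivariant, with trivial action over $\Pa$.

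\subsection{The virtual Dirac bundle}

Let $Y$ be $\tM$ or $\Ha$. Let $\E$ and $\F$ be the universal bundles of the two factors of $Y\times Y$, and let $\pi$ denote projection along $\Sigma$. The virtual Dirac bundle $\D\in K^T(Y\times Y)$ is $-\pi_!$ of the two-term complex defined by the Higgs fields. For $\tM$ and $\Ha$ respectively, this complex is
$$\Hom(\E,\F)\to\Hom(\E,\F)\otimes K\otimes t,$$
$$\PHom(\E,\F)\to\SHom(\E,\F)\otimes K(p+p')\otimes t .$$
Choosing a canonical divisor, we get
\begin{equation}\label{dirac}
\D=(t-1)\,\pi_!(\E^*\otimes\F)+\D_0 .
\end{equation}
Here $\D_0$ is a $\mathbb Z[t]$-linear combination of bundles $\E_x^*\otimes\F_x$ at fixed points $x\in\Sigma$ and, in the parabolic case, of bundles of homomorphisms between graded lines of the flags.

We use the following result of Markman \cite[Lemma 4]{markman}; its proof is valid in the Chow ring, as noted in \cite{mz}. Let $V_0\to V_1\to V_2$ be a complex of vector bundles on a smooth quasi-projective variety. Suppose that the cokernels of $V_1\to V_2$ and $V_1^*\to V_0^*$ are line bundles on a smooth subvariety $\Delta$ of even codimension $k$, and that $V_1-V_0-V_2$ has rank $k-2$. Then $c_k(V_1-V_0-V_2)=[\Delta]$.

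In our case the hypercohomology in degree $0$ consists of morphisms of Higgs bundles, and that in degree $2$ is dual to the morphisms in the opposite direction. A non-zero morphism between stable objects of the same type is an isomorphism, so the hypotheses hold for the diagonal. Applying the result on finite-dimensional approximations to the Borel construction gives
\begin{equation}\label{diag}
[\Delta_Y]=c_{\dim Y}(\D)\in A^T(Y\times Y).
\end{equation}

\section{A vanishing theorem}\label{vanishing}

Let $R_m$ be the graded polynomial ring over $\Q$ with generators $\ell_1,\dots,\ell_r,\ell'_2,\dots,\ell'_r$ of degree $1$ and $P_k(y_j)$ of degree $k$, where $1\leq k\leq r$ and $1\leq j\leq m$. We evaluate its elements on $\Pa\times\Sigma^m$ by setting $\ell_i=c_1(L_i)$ and $\ell_i'=c_1(L_i')$, and taking for $P_k(y_j)$ the pull-back of $k!\ch_k(\E)$ by the $j$th projection. We write $\int_\Pa f\in A(\Sigma^m)$ for the push-forward.

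\begin{theorem}\label{van}
Let $f\in R_m$ be homogeneous with $\deg f<d_r+\nu(r)$. Then $\int_\Pa f=0$, for every degree of the bundles and all generic weights.
\end{theorem}

In other words, these integrals vanish in codimension less than $\nu(r)$. By restricting some of the $y_j$ to points, the same then holds if $f$ also involves Chern classes of $\E_x$ at fixed points $x\in\Sigma$.

We argue by induction on $r$. If $r=1$ then $\Pa\cong\J$, and $\E$ is the Poincar\'e bundle normalized at $p'$, twisted by a multiple of $p'$. Pull-back along multiplication by $2$ on $\J$ multiplies the first Chern class of the Poincar\'e bundle by $2$, and multiplies every integral over $\J$ by $2^{2g}$. So a product of fewer than $2g=d_1+\nu(1)$ such classes has integral zero, as required.

From now on let $r\geq2$, and assume the theorem in smaller rank.

\begin{lemma}\label{wall}
If $\deg f\leq d_r+\nu(r)$, then $\int_\Pa f$ does not depend on the generic weights.
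\end{lemma}

\begin{proof}
It suffices to cross one wall at a general point. We recall the geometry from \cite{bh,thaddeus}. The strictly semistable bundles have two stable factors, parametrized by moduli spaces $\Pa_1,\Pa_2$ of ranks $r_1,r_2$ with generic weights. Number them so that $L_1'$ belongs to the second. On $\Pa_1\times\Pa_2$ we have the bundles of parabolic extensions
$$V_+=\Ext^1(\E_2,\E_1),\qquad V_-=\Ext^1(\E_1,\E_2).$$
Both have positive rank, since $g\geq2$. Let $v$ be the sum of the ranks.

The moduli spaces $\Pa_\pm$ on the two sides have a common blow-up. Its exceptional divisor is
$$\Xi=\PP(V_+)\times_{\Pa_1\times\Pa_2}\PP(V_-),$$
with inclusion $i$ and normal bundle $\mathcal O(-1,-1)$. In particular $d_r=d_{r_1}+d_{r_2}+v-1$. On $\Xi$ the universal bundle $\E_+$ is an extension of $\E_2$ by $\E_1(1,0)$, and $\E_-$ is an extension of $\E_1(0,-1)$ by $\E_2$. On the blow-up the two are related by an elementary modification
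$$0\to\E_+\to\E_-\to i_*\E_1(0,-1)\to0 .$$

Let $f(z)=\sum_k f_kz^k$ be the value of $f$ on $(\E_1\otimes Z)\oplus\E_2$, where $Z$ is a line bundle with $c_1(Z)=z$. Let $h_\pm$ be the two hyperplane classes on $\Xi$. Then
$$f(\E_-)-f(\E_+)=i_*\,\frac{f(-h_-)-f(h_+)}{-h_--h_+}.$$
For the generators of $R_m$ this is Riemann--Roch for $i$, and by the projection formula it passes to products. Pushing forward to $\Pa_1\times\Pa_2$ turns the divided differences into Segre classes:
\begin{equation}\label{cross}
\int_{\Pa_-}f-\int_{\Pa_+}f=\pm\sum_k\int_{\Pa_1\times\Pa_2}f_k\,s_{k+1-v}(V_+\oplus V_-^*).
\end{equation}

By Serre duality, the class of $V_+\oplus V_-^*$ in $K$-theory is
$$\pi_!\bigl(\SHom(\E_2,\E_1)\otimes K(p+p')\bigr)-\pi_!\PHom(\E_2,\E_1).$$
As in (\ref{dirac}) with $t=1$, this involves only fibres at fixed points of $\Sigma$ and graded lines of the flags. So the right side of (\ref{cross}) is a sum of products $\int_{\Pa_1}f'\cdot\int_{\Pa_2}f''$ of integrals to which the induction hypothesis applies. Their degrees satisfy
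$$\deg f'+\deg f''=\deg f+1-v\leq d_{r_1}+d_{r_2}+\nu(r)<d_{r_1}+\nu(r_1)+d_{r_2}+\nu(r_2).$$
Hence one factor in each product vanishes.
\end{proof}

The symmetric group $S_r$ acts on $R_m$ by permuting $\ell_1,\dots,\ell_r$.

\begin{lemma}\label{sign}
If $\deg f\leq d_r+\nu(r)$, then $\int_\Pa wf=\operatorname{sgn}(w)\int_\Pa f$ for all $w\in S_r$.
\end{lemma}

\begin{proof}
Let $w$ exchange $i$ and $i+1$. By Lemma~\ref{wall} we may take the weights close to a general point of the face $a_i=a_{i+1}$. Such a point lies on no wall, because every wall involves $a'$. So $\Pa$ is a $\PP^1$-bundle over the moduli space in which this step of the flag is forgotten. The class $f+wf$ is pulled back from there, and therefore has integral zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{van}]
Fix a power $X$ of $\Sigma$, and put
$$\mathbb A=\bigoplus_{m\geq0}A(X\times\Sigma^m)\otimes R_m ,$$
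graded by the degree in $R_m$. For bundles of degree $b$ define
$$I_b:\mathbb A\to A(X),\qquad I_b(\zeta\otimes f)=\pr_{X*}\Bigl(\zeta\cdot\int_\Pa f\Bigr).$$
In degrees at most $d_r+\nu(r)$ this map is independent of the weights and anti-invariant under $S_r$. It suffices to show that it vanishes in degrees less than $d_r+\nu(r)$, since we may take $X=\Sigma^m$ and let $\zeta$ be the diagonal.

For $1\leq k\leq r$ define an operator on $\mathbb A$, which lowers $m$ by one:
$$\partial_k(\zeta\otimes f)=\sum_{j=1}^m\zeta|_{y_j=p}\otimes\frac{\partial f}{\partial P_k(y_j)}\bigg|_{y_j=p}.$$
In the second factor, setting $y_j=p$ means replacing each $P_l(y_j)$ by $\sum_i\ell_i^l$. The remaining points are renumbered in order. These operators commute with multiplication by the $\ell_i$. Put
$$D_i=\sum_{k=1}^rk\,\ell_i^{k-1}\partial_k .$$
This operator has degree $-1$, and $wD_iw^{-1}=D_{w(i)}$.

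Let $q<d_r+\nu(r)$, and suppose inductively that $I_b$ vanishes in degrees less than $q$. We claim that
\begin{equation}\label{hecke}
I_b\bigl((D_i-D_1)F\bigr)=0\qquad\text{for all $F\in\mathbb A$ of degree $q+1$.}
\end{equation}
The Hecke modification $E\mapsto\ker(E\to L_1)$ identifies $\Pa$ with the moduli space of degree $b-1$ and weights $(a_2,\dots,a_r,a_1+1)$. It permutes the $\ell_i$ by an $r$-cycle $c$, and replaces $P_k(y_j)$ by
$$P_k(y_j)-k\,\ell_1^{k-1}\,[y_j=p].$$
Expanding this substitution, the terms of second and higher order give elements of $\mathbb A$ of degree less than $q$. Hence $I_{b-1}(c^{-1}F)=I_b(F)-I_b(D_1F)$. By Lemma~\ref{sign} it follows that $F\mapsto I_b(D_1F)$ is anti-invariant. If $w(1)=i$, we obtain
$$I_b(D_iF)=\operatorname{sgn}(w)\,I_b(D_1w^{-1}F)=I_b(D_1F),$$
which is (\ref{hecke}).

The operators $D_i-D_1$, for $2\leq i\leq r$, are linear combinations of $\partial_2,\dots,\partial_r$. The determinant of the coefficients is a non-zero constant times $\delta=\prod_{i<j}(\ell_i-\ell_j)$. By Cramer's rule there are homogeneous polynomials $C_i(\ell)$ with
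$$\delta\,\partial_2=\sum_i(D_i-D_1)\,C_i(\ell).$$

Finally, $\partial_2$ is surjective. To see this, let $\theta(\zeta\otimes f)=(\zeta\times[\Sigma])\otimes fP_2(y_{m+1})$. Then $\partial_2\theta-\theta\partial_2=1$, and $\partial_2$ is locally nilpotent, so
$$F=\partial_2\sum_{k\geq0}\frac{(-1)^k}{(k+1)!}\,\theta^{k+1}\partial_2^kF .$$
An anti-invariant element of degree $q$ is divisible by $\delta$, so it lies in the image of $\delta\,\partial_2$. By (\ref{hecke}) it is killed by $I_b$. As $I_b$ is anti-invariant, it vanishes in degree $q$.
\end{proof}

\section{The class of the zero section}\label{zero}

By the \emph{zero section} of a moduli space or stack of Higgs objects we mean the locus $\Phi=0$.

\begin{proposition}\label{smooth}
The class $[\Pa]\in A^T(\Ha)$ is divisible by $u^{\nu(r)}$.
\end{proposition}

\begin{proof}
Restrict (\ref{diag}) to $\Pa\times\Ha$ and push forward to $\Ha$. This gives $[\Pa]=\int_\Pa c_{2d_r}(\D)$. By (\ref{dirac}) and Riemann--Roch,
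$$\ch(\D)=(e^u-1)\,\pi_*\bigl(\ch(\E^*)\ch(\F)\operatorname{td}(\Sigma)\bigr)+\ch(\D_0).$$
Thus each integration over $\Sigma$ comes with a factor $u$. A product of $m$ integrals over $\Sigma$ is an integral over $\Sigma^m$. Since $c_{2d_r}(\D)$ is a polynomial in the components of $\ch(\D)$, the class $[\Pa]$ is a sum of terms
$$u^m\,\pr_{\Ha*}\Bigl(w\cdot\int_\Pa f\Bigr),\qquad w\in A^T(\Ha\times\Sigma^m).$$
Here $f$ is a polynomial in the generators of $R_m$ and in Chern classes at fixed points of $\Sigma$. If $m<\nu(r)$, every cycle on $\Sigma^m$ has codimension less than $\nu(r)$, so $\int_\Pa f=0$ by Theorem~\ref{van}.
\end{proof}

We need the same statement with no stability condition, and for sheaves which may have torsion. Let $\Higgs_{r,b}$ be the stack of coherent Higgs sheaves of rank $r\geq1$ and degree $b$. Its zero section is the smooth stack $\Coh_{r,b}$.

\begin{theorem}\label{stack}
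On every $T$-invariant open substack of finite type of $\Higgs_{r,b}$, the class $[\Coh_{r,b}]$ is divisible by $u^{\nu(r)}$.
\end{theorem}

We add one stratum at a time, in the manner of Atiyah and Bott \cite{ab}. This will be done for two kinds of stack $\U$.
\begin{enumerate}
\item[(a)] Parabolic Higgs bundles of rank $r$ and degree $b$ whose Harder--Narasimhan polygon lies below a given one. Objects carry their Harder--Narasimhan filtration.
\item[(b)] Higgs sheaves of rank $r$ and degree $b$ with $H^1(E(Np))=0$ for a given $N$. Objects are filtered by their torsion subsheaf.
\end{enumerate}
These stacks are of finite type, and they are open in the full stacks and exhaust them. The numerical type of the filtration divides $\U$ into finitely many strata. For a stratum $\cS$, let $\cZ$ be the stack of associated graded objects.

There are no non-zero morphisms from a step of the filtration to the quotient by that step. By Serre duality, $\Ext^2$ in the opposite direction vanishes. Hence $\gr:\cS\to\cZ$ is an iterated vector bundle stack, and $\gr^*$ is an isomorphism on $A^T$ \cite{kresch}.

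\begin{lemma}\label{glue}
Suppose that for every stratum the zero section of $\cZ$ is divisible by $u^k$ in $A^T(\cZ)$. Then the zero section of $\U$ is divisible by $u^k$ in $A^T(\U)$.
\end{lemma}

\begin{proof}
Let $y$ be the class of the zero section, and let $i:\cS\to\U$ be a closed stratum. By induction on the number of strata, $y$ is divisible by $u^k$ on the complement of $\cS$. So
\begin{equation}\label{excision}
y=u^ky'+i_*\gr^*w,\qquad y'\in A^T(\U),\quad w\in A^T(\cZ).
\end{equation}
We show that $u^k$ divides $w$.

Write $\U=[X/G]$, where $X$ parametrizes objects with a basis of the sections of a large twist, and $G$ is a general linear group. The action of $T$ on $X$ commutes with $G$. The grading defines a cocharacter $\lambda$ of $G$, with centralizer $L$, such that $\cZ=[Z/L]$ for an open subscheme $Z$ of the fixed scheme $X^\lambda$.

Let an extra copy of $\C^*$, with equivariant parameter $z$, act on $X$ through $\lambda$. Push-forward from $X^\lambda$ to $X$ becomes an isomorphism when $z$ is inverted. This is the localization theorem \cite{eg2}, which requires no smoothness; we apply it to the Borel approximations for $L\times T$. Restricting from $G\times T$ to $\C^*\times L\times T$, inverting this push-forward and restricting to $Z$, we obtain a $\Q[u]$-linear map
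$$\loc:A^T(\U)\longrightarrow A^T(\cZ)((z^{-1})).$$

The zero section in $X$ is smooth. So $\loc(y)$ is the class of the zero section of $\cZ$ divided by the Euler class of a normal bundle. That bundle extends to $Z$, because it depends only on the underlying graded sheaf with its basis and flags. Thus $u^k$ divides $\loc(y)$. By (\ref{excision}) it also divides $\loc(i_*\gr^*w)$.

Let $S\subset X$ be the preimage of $\cS$. Then $S=G\times_PY$, where $P$ is the parabolic subgroup of $\lambda$ and $Y$ is the attracting scheme of $Z$. The map $Y\to Z$ is smooth, because $\gr$ is. Hence $Z\subset S$ is a regular embedding. Its normal bundle has non-zero $\lambda$-weights; let $\varepsilon(z)$ be its Euler class. By the self-intersection formula, $\varepsilon(z)\loc(i_*\gr^*w)$ is the Gysin restriction of $\gr^*w$ to $Z$. This is a polynomial in $z$ with constant term $w$. So $u^k$ divides $w$.
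\end{proof}

\begin{proof}[Proof of Theorem~\ref{stack}]
In case (a), choose weights which together with $1$ are linearly independent over $\Q$. Then the weights induced on every subquotient are generic. Each $\cZ$ is a product of stacks $\Ha_j\times B\C^*$, of ranks $r_j$ with sum $r$. By Proposition~\ref{smooth}, its zero section is divisible by $u^{\sum\nu(r_j)}$, and $\sum\nu(r_j)\geq\nu(r)$. By Lemma~\ref{glue}, the zero section of the stack of parabolic Higgs bundles is divisible by $u^{\nu(r)}$ on each $\U$.

On this stack the residues at $p$ and $p'$ form a section of $\Omega\otimes t$, where $\Omega$ is the cotangent bundle along the two flag varieties. The zero locus is the bundle of pairs of flags over the stack of ordinary Higgs bundles. Apply the localized top Chern class of this section, and then push forward along the flag varieties. Both operations are $\Q[u]$-linear. They take the parabolic zero section to the ordinary one multiplied by the fibre integral of $c_{top}(\Omega\otimes t)$, which is $(r!)^2$. This proves the theorem on the locus of locally free Higgs sheaves, in every degree.

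In case (b), each $\cZ$ is the product of a stack of torsion Higgs sheaves and a stack of finite type of locally free Higgs sheaves of rank $r$. Its zero section is therefore divisible by $u^{\nu(r)}$, and Lemma~\ref{glue} finishes the proof.
\end{proof}

\section{Cycles on the nilpotent cone}\label{cone}

Throughout this section $X$ is a quasi-projective variety with an action of $T$.

\begin{theorem}\label{nilp}
The image of $A^T(\Lambda\times X)\to A^T(\tM\times X)$ is divisible by $u^{\nu(n)}$.
\end{theorem}

Let $\alpha=(r_j,e_j)_{j=1}^s$ be the type of a fixed point. Let $\cQ_\alpha$ be the scheme of points of $\tM$ together with a filtration
$$0=E_0\subset E_1\subset\dots\subset E_s=E$$
by Higgs subsheaves, such that $E_j/E_{j-1}$ has rank $r_j$ and degree $e_j$. The quotients may have torsion. The projection $\rho:\cQ_\alpha\to\tM$ is projective. Let $Q_\alpha\subset\cQ_\alpha$ be the closed subscheme where $\Phi(E_j)\subset E_{j-1}\otimes K$ for all $j$. It lies over $\Lambda$. A point of $F_\alpha$ lifts to $Q_\alpha$ by its \emph{standard} filtration $E_j=E^1\oplus\dots\oplus E^j$.

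Extensions of one bounded family of Higgs sheaves by another are governed by a complex of vector bundles $V_0\to V_1\to V_2$. Their stack is the zero locus of a section of $V_2$ on $[V_1/V_0]$. Flat pull-back and the localized top Chern class, applied $s-1$ times, therefore define a $\Q[u]$-linear pull-back along $\cQ_\alpha\to\prod_j\Higgs_{r_j,e_j}$. This is the construction behind the Hall product of \cite{ss}. Applied to $\prod_j[\Coh_{r_j,e_j}]$ it gives a class $[Q_\alpha]^{vir}\in A^T(Q_\alpha)$, of dimension
$$\sum_jr_j^2(g-1)+\sum_{i<j}r_ir_j(2g-2)+1=d .$$
The last summand comes from passing from the stack to the moduli space. Every component of $Q_\alpha$ has dimension at least $d$. On an open set of dimension $d$, the class $[Q_\alpha]^{vir}$ is a combination of all the components with positive coefficients \cite[\S7.1]{fulton}. By Theorem~\ref{stack},
\begin{equation}\label{divisible}
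\text{the image of $[Q_\alpha]^{vir}$ in $A^T(\cQ_\alpha)$ is divisible by $u^{\nu(n)}$.}
\end{equation}

\begin{lemma}\label{triangular}
The set $\rho(Q_\alpha)$ lies in the union of $F_\alpha^-$ and of the $F_\beta^-$ with $\mu(\beta)<\mu(\alpha)$. Over $F^-_\alpha$ the scheme $Q_\alpha$ is finite, and its only points over $F_\alpha$ are the standard filtrations.
\end{lemma}

\begin{proof}
A fixed point of $Q_\alpha$ is a fixed Higgs bundle $E=\bigoplus E^i$, of some type $\beta$, with a filtration by graded subsheaves $E_j$. The subsheaves
$$W_c=\bigoplus_i\,(E^i\cap E_{i+c}),\qquad c\in\mathbb Z,$$
are preserved by $\Phi$. By stability,
$$\mu(\alpha)-\mu(\beta)=\sum_c c\,\odeg(W_c/W_{c-1})=-\sum_c\odeg\,W_c\geq0 .$$
Equality holds only if each $W_c$ is $0$ or $E$. In that case $\beta=\alpha$ and the filtration is standard. Since $Q_\alpha$ is projective, each of its points has a limit at infinity, and the first claim follows.

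The fibre over a point of $F_\alpha$ is a projective $T$-scheme with exactly one fixed point, so it is a single point. The locus in $F_\alpha^-$ over which the fibre has positive dimension is closed, $T$-invariant and disjoint from $F_\alpha$. Hence it is empty.
\end{proof}

Below, $f$ denotes a polynomial in the equivariant Chern classes of the universal quotients $\E_j/\E_{j-1}$, pulled back to $\cQ_\alpha\times\Sigma^m$ by the $m$ projections. We restrict it to $F_\alpha\times\Sigma^m$ by the standard filtration. We write $\pi$ for projection along $\Sigma^m$. The next argument follows \cite{markman,bulles}.

\begin{lemma}\label{generate}
The $\Q[u]$-module $A^T(F_\alpha\times X)$ is generated by the classes $\pi_*\bigl(f\cap([F_\alpha]\times\zeta)\bigr)$, with $m\geq0$ and $\zeta\in A^T(\Sigma^m\times X)$.
\end{lemma}

\begin{proof}
Restrict (\ref{diag}) to $F_\alpha\times F_\alpha$ and set $u=1$. The left side becomes $[\Delta_{F_\alpha}]$ times the Euler class of the normal bundle of $F_\alpha$. This Euler class is a non-zero constant plus a nilpotent class, so its inverse is a polynomial in it. Up to trivial summands, the normal bundle is the moving part of the restriction of $\D$ to $\Delta_{F_\alpha}$. Riemann--Roch therefore expresses $[\Delta_{F_\alpha}]$ as a sum of classes $\pi_*(f\cdot w)$. Here $f$ is taken non-equivariantly on the first factor, and $w\in A(F_\alpha\times\Sigma^m)$ comes from the second.

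Letting this correspondence act on $A^T(F_\alpha\times X)$ shows that our classes generate modulo $u$. The module is graded and vanishes in large dimensions, so they generate it.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{nilp}]
Consider the classes
$$Z_\alpha(f,\zeta)=\rho_*\pi_*\bigl(f\cap([Q_\alpha]^{vir}\times\zeta)\bigr)\in A^T(\rho(Q_\alpha)\times X).$$
The class $f$ is defined on all of $\cQ_\alpha\times\Sigma^m$, and $\rho$ is proper on $\cQ_\alpha$. So by (\ref{divisible}) the image of $Z_\alpha(f,\zeta)$ in $A^T(\tM\times X)$ is divisible by $u^{\nu(n)}$. It remains to show that these classes generate $A^T(\Lambda\times X)$.

Filter $\Lambda$ by the values of $\mu$. By Lemma~\ref{triangular} and the excision sequence, it suffices to show for each $\alpha$ that the restrictions of the $Z_\alpha(f,\zeta)$ generate $A^T(F^-_\alpha\times X)$. Gysin restriction identifies this group with $A^T(F_\alpha\times X)$.

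Over $F_\alpha^-$ the scheme $Q_\alpha$ is finite, hence of pure dimension $d$. It is non-empty over each component. So $[Q_\alpha]^{vir}$ has positive degree over each component of $F_\alpha^-$. The preimage of $F_\alpha$ is, as a set, the standard copy of $F_\alpha$, and the refined Gysin restriction of $[Q_\alpha]^{vir}$ to it is this degree times the fundamental class. Hence $Z_\alpha(f,\zeta)$ restricts to $\pi_*(f\cap([F_\alpha]\times\zeta))$, multiplied on each component by a fixed positive integer. These classes generate by Lemma~\ref{generate}.
\end{proof}

\section{Proof of Theorems~\ref{main} and \ref{chow}}\label{proofs}

\subsection{Divisibility in Chow groups}

Take the closure of $\{(\tau\cdot x,x,\tau):\tau\in\C^*\}$ in $\tM\times\tM\times\C$. It is invariant under the diagonal action of $T$ on the first two factors. Its fibre at $\tau=1$ is the diagonal, and its fibre at $\tau=0$ lies in $\Lambda\times\tM$. Theorem~\ref{nilp} with $X=\tM$ now shows that $u^{\nu(n)}$ divides $[\Delta_{\tM}]$.

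We have $\tM=H^0(K)\times\M'$, where $\M'=(\M\times\J)/\Gamma$. Under homotopy invariance $[\Delta_{\tM}]$ corresponds to $u^g[\Delta_{\M'}]$. There is no $u$-torsion, and $\nu(n)-g=(n-1)(g-1)$, so $u^{(n-1)(g-1)}$ divides $[\Delta_{\M'}]$. Pull this class back to $(\M\times\{0\})\times(\M\times\J)$ and push it forward along $\J$. The result is the sum of the graphs of the elements of $\Gamma$ acting on $\M$. Its image in $\M/\Gamma\times\M/\Gamma$ is a positive multiple of the diagonal. This proves the divisibility statements of Theorem~\ref{chow}.

\begin{proof}[Proof of Corollary~\ref{cor}]
Setting $u=0$, the sum of the graphs is zero in $A(\M\times\M)$. Restrict it to $V\times\M$, where $V\subset\M$ is a complete subvariety, and push forward to $\M$. We find that the sum of the $\Gamma$-translates of $V$ is zero in $A(\M)$. This gives the first part.

By Theorem~\ref{nilp}, $u^{\nu(n)}$ divides $[\tN]\in A^T(\tM)$. So it divides the restriction $\sum_kc_k(T^*_{\tN})u^{d-k}\in A(\tN)[u]$. Thus $c_k(T_{\tN})=0$ for $k>d-\nu(n)=n(n-1)(g-1)$. The normal bundle of $\N$ in $\tN$ is trivial, and the second part follows.
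\end{proof}

\subsection{Divisibility in cohomology}

We now use complex coefficients. The forgetful map of $\tM$ sends $x$ to $\pr_{2*}(\pr_1^*x\cup[\Delta_{\tM}])$, so it is divisible by $u^{\nu(n)}$. Since $\tM=(\M\times T^*\J)/\Gamma$, we have
\begin{equation}\label{product}
j_{\tM}=u^g\,(j_\M)^\Gamma\otimes\mathrm{id}_{H^*(\J)} .
\end{equation}
This proves the divisibility in Theorem~\ref{main} on the $\Gamma$-invariant part.

Define the \emph{order} of a $T$-equivariant complex $\cI$ on a Hitchin base to be the largest $k$ such that $u^k$ divides the map $H^*_{T,cpt}(\cI)\to H^*_T(\cI)$. By the equivariant decomposition theorem \cite{bl}, the direct images considered below are sums of shifts of simple equivariant perverse sheaves. As $T$ is connected, a perverse sheaf has at most one equivariant structure. So the order of such a direct image depends only on its non-equivariant simple constituents.

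Let $\kappa$ be a character of $\Gamma$ of order $m>1$. It corresponds to an element $\gamma\in\Gamma$ and to a cyclic \'etale cover $\Sigma'\to\Sigma$ of degree $m$. Let $\tM'$ be the moduli space of stable Higgs bundles of rank $n/m$ and degree $e$ on $\Sigma'$. Let $\M^\kappa\subset\tM'$ be the locus where the direct image on $\Sigma$ has our fixed determinant and trace zero.

We use the following results of Maulik and Shen \cite[\S1 and Theorem 3.2]{ms1}. Up to a shift, the $\kappa$-part of the direct image of $\C_\M$ on the Hitchin base is isomorphic to the $\kappa$-part of the direct image from the fixed locus of $\gamma$. This fixed locus is the quotient of $\M^\kappa$ by the Galois group. Moreover $\Gamma$ permutes the components of $\M^\kappa$ transitively, and $\kappa$ is trivial on their stabilizer.

Multiplication by a locally constant function therefore identifies the $\kappa$-part of $j_{\M^\kappa}$ with its $\Gamma$-invariant part. So the $\kappa$-part of $j_\M$ is a direct summand of $(j_{\M^\kappa})^\Gamma$. Now $\tM'=(\M^\kappa\times T^*\J)/\Gamma$, and $\Sigma'$ has genus $m(g-1)+1$. By the result for $\tM'$ and the analogue of (\ref{product}), the map $(j_{\M^\kappa})^\Gamma$ is divisible by $u$ to the power
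$$\frac nm\cdot m(g-1)+1-g=(n-1)(g-1).$$
This proves the divisibility in Theorem~\ref{main}.

\subsection{The exponents are optimal}

\begin{lemma}\label{stalk}
Let $\cI$ be a simple perverse constituent of $Rh_*\C$ whose stalk at the origin is non-zero in degree $-k$. Then $\cI$ has order at most $k$.
\end{lemma}

\begin{proof}
Since $T$ contracts $B$, the group $H^*_{T,cpt}(\cI)$ is the cohomology with support at the origin. The module $H_T^*(\cI)$ is free, being a summand of $H^*_T(\tM)$, and its reduction modulo $u$ is the stalk.

If $\cI$ is supported at the origin, its order is zero. Otherwise $k\geq1$, and the cohomology with support at the origin lies in positive degrees. So $H^i_T(\cI)\to H^i_T(B\setminus0,\cI)$ is an isomorphism for $i<0$. The target is the cohomology in degree $i+1$ of a semisimple perverse sheaf of geometric origin on the weighted projective space $\PP(B)$, and $u$ acts as a non-zero multiple of an ample class.

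By hard Lefschetz, a non-zero class of degree $-k$ in the stalk lifts to a class $x\in H^{-k}_T(\cI)$ such that $u^kx$ vanishes on $B\setminus0$. Then $u^kx$ lies in the image of the forgetful map. By freeness it is not divisible by $u^{k+1}$.
\end{proof}

Put $b=n(n-1)(g-1)=d-\nu(n)$. Earl and Kirwan \cite{ek} show that the Pontryagin ring of $\N$ is non-zero in degree $2b$. So some polynomial $x$ in the Chern classes of $\End(\E_p)$ is non-zero in $H^{2b}(\tM)$. On the character variety this class has weight $2b$.

Write $Rh_*\C=\bigoplus_i\cI_i[-i-d]$, with $\cI_i$ perverse. The $P=W$ theorem \cite{hmms,ms2} says that the classes of weight at most $2b$ are those which come from the summands with $i\leq b$. Thus for some $i\leq b$ the stalk of $\cI_i$ at the origin is non-zero in degree $2b-i-d\geq-\nu(n)$. By Lemma~\ref{stalk}, $j_{\tM}$ is not divisible by $u^{\nu(n)+1}$. By (\ref{product}), $(j_\M)^\Gamma$ is not divisible by $u^{(n-1)(g-1)+1}$.

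Any further divisibility of a diagonal would pass to the forgetful map, so the exponents in Theorem~\ref{chow} are optimal as well. This completes the proofs of Theorems~\ref{main} and \ref{chow}. \qed

\begin{remark}
The divisibility extends to degrees not coprime to $n$, in intersection cohomology. Kinjo and Koseki \cite{kk} show that the intersection complex of the moduli space of semistable Higgs bundles is a summand of its BPS sheaf, and that the direct image of the BPS sheaf on $B$ does not depend on the degree. So the constituents in any degree occur among those of $Rh_*\C$. Hence the equivariant forgetful map on intersection cohomology is divisible by $u^{n(g-1)+1}$ for $GL_n$ in every degree.
\end{remark}

\end{document}
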